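# Szabó's differential is the leading term of the spectral sequence from Khovanov homology to real monopole Floer homology

Claude

*Autonomous unpublished manuscript*

**Abstract.** J. Li constructed a spectral sequence from reduced Khovanov homology to real monopole Floer homology. We show that his complex is equivalent to Szabó's explicit combinatorial complex, plus terms that raise the homological grading by at least 3 and lower the δ-grading by at least 2. This identifies the $E_3$ page for every link and gives a spectral sequence from Szabó homology to real monopole Floer homology. It determines all pages for links of Khovanov width at most two. The same proof works for ordinary monopoles, where it proves one inequality of Szabó's conjecture for all links, and equality in width at most three.

## 1. Results

All homology is over $\mathbb F=\mathbb F_2$. Let $(L,p)$ be a based link in $S^3$, let $\Sigma(L)$ be its branched double cover, and let $D$ be a based diagram of the mirror $\bar L$. The reduced Khovanov complex $CKhr(D)$ has gradings $h$, $q$ and $\delta=q/2-h$. The *width* of a δ-graded vector space is $\max\delta-\min\delta+1$.

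### Previous results

Li [L2, Theorem 1.1] constructed an $h$-filtered complex computing $\widetilde{HMR}(L,p)$. Its spectral sequence has $E_2=Khr(\bar L)$, and the pages from $E_2$ on are invariants of $(L,p)$. It is the real version of Bloom's complex for $\widetilde{HM}(\Sigma(L))$ [Bl], which follows Ozsváth and Szabó [OS].

Xiao [X] proved that $\dim\widetilde{HMR}(L,p)\le\dim\widetilde{HM}(\Sigma(L))$ when $\det L\ne0$. Later work treats gradings and the Euler characteristic in the real theory [LM, L3], and integer coefficients in Bloom's [QY]. To my knowledge, no differential beyond $d_1$ has been identified in general in either monopole spectral sequence. The Heegaard Floer version can be computed algorithmically [LOT].

Szabó [Sz] defined an explicit differential $d^{Sz}=d_1+d_2+\cdots$ on $CKhr(D)$. Here $d_1$ is Khovanov's differential, and $d_k$ raises $h$ by $k$ and lowers δ by 1. Its homology $Sz(\bar L)$ and the pages $E_r^{Sz}$, $r\ge2$, of its $h$-filtration are invariants of the based link. Szabó conjectured that his theory computes $\widehat{HF}$ of the branched double cover, and Seed [Se] gave extensive computational evidence. I know of no proved general comparison between $d^{Sz}$ and these Floer differentials.

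### New results

**Theorem A.** There is a differential $d^{Sz}+\varepsilon$ on $CKhr(D)$ with the following properties.

1. Every term of $\varepsilon$ raises $h$ by at least 3 and lowers δ by at least 2.
2. There is an $h$-filtered chain map from $(CKhr(D),d^{Sz}+\varepsilon)$ to Li's complex that is an isomorphism on $E_1$, hence on all later pages and on homology.

The same holds for Bloom's complex, with an $\varepsilon$ whose terms lower δ by at least 3.

Here $d^{Sz}$ is formed using one of the two orientations of the projection sphere, the same one for all diagrams. Changing this orientation amounts to turning $D$ over in $S^3$, so it does not affect $Sz(\bar L)$ or $E_r^{Sz}$.

**Corollary B.** Let $E_r$ be Li's spectral sequence.

1. There is a spectral sequence from $Sz(\bar L)$ to $\widetilde{HMR}(L,p)$. In particular
$$\dim\widetilde{HMR}(L,p)\le\dim Sz(\bar L)\le\dim Khr(\bar L).$$
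2. $(E_2,d_2)\cong(E_2^{Sz},d_2)$, and so $E_3\cong E_3^{Sz}$.
3. For every $R\ge2$, $\ \sum_{r=2}^R\dim E_r\le\sum_{r=2}^R\dim E_r^{Sz}$.
4. If $Khr(\bar L)$ has width at most 2, then $(E_r,d_r)\cong(E_r^{Sz},d_r)$ for all $r\ge2$.
5. If $Sz(\bar L)$ has width at most 2, then $\widetilde{HMR}(L,p)\cong Sz(\bar L)$.

**Corollary C.** Corollary B holds for Bloom's spectral sequence and $\widetilde{HM}(\Sigma(L))$, with width 3 in place of width 2. Hence
$$\dim\widehat{HF}(\Sigma(L))\le\dim Sz(\bar L)$$
for every link, with equality if $Sz(\bar L)$ has width at most 3.

**Corollary D.** If $Sz(\bar L)$ has width at most 2, in particular if $Khr(\bar L)$ does, then
$$\dim\widetilde{HMR}(L,p)=\dim Sz(\bar L)=\dim\widehat{HF}(\Sigma(L)).$$

Corollary D applies to all knots of Turaev genus at most one [CKS], which include the almost alternating and Montesinos knots. For these knots Xiao's inequality is therefore an equality. For $T(3,5)$, Li's upper bound is $\dim Khr=7$, while ours is the exact value 1.

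The width hypothesis cannot be relaxed. The knot $T(3,7)$ has Khovanov width 3 and $\dim\widetilde{HMR}=1$ [L2, §2.3], but $\dim\widehat{HF}(\Sigma(2,3,7))=3$. By Corollary C, it follows that $\varepsilon$ cannot always be removed in the real theory. We do not compute $\varepsilon$, and we do not claim that the intermediate pages in B(1) are link invariants.

### Method

We lift both complexes to a group ring. Each vertex complex then becomes a free resolution of $\mathbb F$, and vanishing of Koszul homology leaves almost no freedom in the leading terms of the differential. The one remaining unknown is a Laurent polynomial attached to "ladybug" squares. The relation $d^2=0$ on a single four-crossing diagram forces it to be constant.

Twisting the cube is an idea of Baldwin, Ozsváth and Szabó, developed in [KK] and, for Khovanov homology, in [R]. The rational function in Lemma 5 is essentially the spanning-tree differential of [KK]. Our twisting of $d^{Sz}$ extends Seed's basepoint map [Se]. Baldwin [Ba] conjectured a δ-grading on the Heegaard Floer pages, and Daemi [D] studied a related filtration in abelian gauge theory.

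## 2. Twisted cubes

### Configurations and weights

A *configuration* $C$ consists of disjoint circles in the oriented $S^2$, a basepoint on one of them, and $N$ ordered disjoint arcs meeting the circles exactly at their endpoints. The endpoints cut the circles into *segments*. A circle without endpoints is *passive* and counts as one segment; the other circles are *active*.

For $v\subset\{1,\dots,N\}$, let $C_v$ be the set of circles obtained by surgery on the arcs in $v$. We regard each such circle as a set of segments. For $v\subset u$, the *face* $C[v,u]$ is $C_v$ together with the arcs in $u\setminus v$. Its *length* is $|u\setminus v|$. A diagram gives a configuration, namely its 0-resolution with one arc per crossing, and every configuration arises in this way.

Let $G(C)$ be the group of integer functions $w$ on segments, modulo constants, such that
$$w(e_1)-w(e_2)+w(e_3)-w(e_4)=0\tag{1}$$
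whenever $e_1,\dots,e_4$ are the segments around an arc in cyclic order. We write $w$ multiplicatively as $\prod t_e^{w(e)}$ and call it a *weight*. Put $G_{vu}=G(C[v,u])\subset G(C)$. The group of a face contains the groups of its subfaces.

For $c\in C_v$ put $t_c=\prod_{e\in c}t_e$. The group $G_v=G_{vv}$ is free abelian on the $t_c$ with $c$ unbased. Let $r_v=|C_v|-1$ be its rank. For a face of length one, $G_{vu}$ is the larger of $G_v$ and $G_u$.

The quotient $G(C)/G_vG_u$ is torsion-free. Indeed, consider the bipartite graph with vertex set $C_v\sqcup C_u$ and one edge per segment. The functions representing elements of $G_vG_u$ are its coboundaries, and the first cohomology of a graph is free.

### Koszul complexes

Let $K_v$ be the free $\mathbb F[G_v]$-module on labelings of $C_v$ by $1$ and $x$ in which the based circle is labeled $x$. Give it the differential
$$\sigma_0=\sum_c(1+t_c)\,x_c,$$
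where $x_c$ multiplies the label of $c$ by $x$, and $x^2=0$. This is the Koszul resolution of $\mathbb F$. Its homology is generated by the all-$x$ labeling $\xi_v$.

The *Koszul degree* of a labeling is $\frac12(\#1-\#x)$, counted over unbased circles. Up to an overall constant, δ is the Koszul degree minus $|v|/2$.

Let $\mathcal H_{vu}$ be the complex of $\mathbb F[G_{vu}]$-linear maps from $K_v$ to $K_u$, after extension of scalars. Its differential is $\partial\psi=\sigma_0\psi+\psi\sigma_0$. "Setting $t=1$" means sending every weight to 1. This kills $\sigma_0$, and hence kills all boundaries in $\mathcal H_{vu}$.

**Lemma 1.**

1. $H(\mathcal H_{vu})$ vanishes in positive Koszul degree.
2. It vanishes in Koszul degree 0 unless $G_v=G_u$. If $G_v=G_u$, a cycle of Koszul degree 0 is a boundary exactly when it induces zero on homology.
3. For a face of length one, it is one-dimensional in Koszul degree $-\frac12$.

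*Proof.* By self-duality of Koszul complexes, $\mathcal H_{vu}$ is the Koszul complex on the $n=r_v+r_u$ elements $1+t_c$ given by the unbased circles of $C_v$ and $C_u$. Homological degree $i$ corresponds to Koszul degree $i-n/2$.

The ring is a Laurent polynomial ring, and these elements generate an ideal of height $\operatorname{rank}(G_vG_u)$. By depth sensitivity [BH, Theorem 1.6.17], the homology vanishes for
$$i>n-\operatorname{rank}(G_vG_u)=\operatorname{rank}(G_v\cap G_u).$$
Now $\operatorname{rank}(G_v\cap G_u)\le n/2$. Equality forces $G_v=G_u$, since both subgroups have torsion-free quotient. In that case the last assertion of (2) is the comparison theorem for free resolutions. This proves (1) and (2).

In (3), the elements from the larger of $C_v,C_u$ form a regular sequence with quotient $\mathbb F$. A change of basis replaces the other $(n-1)/2$ elements by zero. The homology is therefore an exterior algebra over $\mathbb F$ on $(n-1)/2$ generators, and its top part lies in Koszul degree $-\frac12$. ∎

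A *ladybug* is a configuration with two arcs whose four endpoints alternate on one circle. Passive circles are allowed.

A face of length two with $G_v=G_u$ is a ladybug. Indeed, $C_v$ and $C_u$ then partition the segments in the same way, so neither arc joins different circles. If the endpoints did not alternate on one circle, surgery would increase the number of circles by two.

### The definition

A *twisted cube* on $C$ consists of the following data:

- for each $v$, a graded, bounded-below complex $P_v$ of free $\mathbb F[G_v]$-modules with total homology $\mathbb F$;
- for $v\subset u$, maps $f_{vu}:P_v\to P_u$ with coefficients in $\mathbb F[G_{vu}]$, where $f_{vv}$ is the differential of $P_v$ and $f=\sum f_{vu}$ satisfies $f^2=0$.

Write $f_k$ for the part of length $k$. We require:

**(a)** $f_0$ and $f_1$ have degree $-1$. So do those terms of each length-two map $f_{vu}$ whose weights lie in $G_vG_u$.

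**(b)** After setting $t=1$, each split edge induces an injection on homology, and each merge edge induces a surjection.

An *equivalence* is a chain map $g=\sum_{v\subset u}g_{vu}$, with the same condition on coefficients, such that $g_0$ is a quasi-isomorphism and $g_0,g_1$ have degree 0 after an overall grading shift. Two cubes are *equivalent* if there are equivalences in both directions. An equivalence restricts to each face. At $t=1$ it is an isomorphism on the $E_1$ page of the filtration by $|v|$, because $g_0$ is a homotopy equivalence.

We use two standard operations, both of which produce equivalent cubes.

*Transfer.* Suppose given graded homotopy equivalences $\iota:P'_v\to P_v$ and $\pi:P_v\to P'_v$, with homotopies $H$ from $\iota\pi$ to the identity. Put $f_+=f-f_0$. The perturbation lemma gives the differential
$$f'=f'_0+\sum_{n\ge0}\pi f_+(Hf_+)^n\iota,\tag{2}$$
with equivalences $\sum(Hf_+)^n\iota$ and $\sum\pi(f_+H)^n$. All these sums are finite.

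*Conjugation.* Let $\eta$ have length $k\ge1$. Conjugating by $1+\eta$ leaves $f_i$ unchanged for $i<k$ and adds $f_0\eta+\eta f_0$ to $f_k$. We use this only when it preserves (a), and with $\eta$ of degree 0 if $k=1$.

## 3. The input from gauge theory

We treat the real and ordinary theories together, and index the cube as in the Khovanov complex of the mirror.

The surgeries of $C$ trace out a surface in $[0,1]\times S^2\subset[0,1]\times S^3$. Its branched double cover $W$ contains hypersurfaces $Y_v\cong\#^{r_v}S^1\times S^2$ and cobordisms $W_{vu}$. In Li's and Bloom's complexes, the vertex $v$ carries the cone of a map between two copies of the "to" complex $\check C(Y_v)$. This map induces $\upsilon_p$ in the real theory and $U$ in the ordinary one. The components of the differential count possibly broken solutions over families of metrics, either on $W_{vu}$, or on $W_{vu}$ minus a ball with a fixed critical point on the extra $S^3$ end.

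We use four known facts.

**(G1)** The total differential squares to zero [L2, §4.4], [Bl, §8].

**(G2)** The complexes for two choices of metrics and perturbations are related by a filtered chain map. It is defined by counts of the same kind and is a continuation quasi-isomorphism at each vertex [L2, §4.5], [Bl, Theorem 7.4].

**(G3)** Splits induce injections and merges induce surjections on the homology of the vertex complexes [L2, §4.5], [Bl, Corollary 9.2].

**(G4)** Give $Y_v$ an invariant metric of positive scalar curvature, and perturb by a small perfect Morse function on $T_v=H^1(Y_v;\mathbb R)/H^1(Y_v;\mathbb Z)$. The following then hold [L1, §14], [L2, §2.3], [KM, §36].

- $\check C(Y_v)$ is generated by reducibles $(a,i)$ in the torsion spin$^c$ structure, where $a$ is a critical point on $T_v$ and $i\ge0$.
- Trajectories project to Morse flow lines. Over an isolated flow line from $a$ to $b$, an odd number run from $(a,i)$ to $(b,i)$.
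- The mod 2 differential vanishes, and $\upsilon_p$ (respectively $U$) sends $(a_{\min},i)$ to $(a_{\min},i-1)$.

**Proposition 2.** In either theory, every configuration has a nonempty class of twisted cubes, called *Floer cubes*, with the following properties.

- **(F1)** The class is preserved by restriction to faces and by orientation-preserving diffeomorphisms of $S^2$.
- **(F2)** Any two Floer cubes on the same configuration are equivalent.
- **(F3)** Inverting all weights in a Floer cube gives a Floer cube.
- **(F4)** At $t=1$, a Floer cube maps to Li's (respectively Bloom's) complex by a filtered chain map that is an isomorphism on $E_1$.
- **(F5)** In the ordinary theory, every term of the differential has odd degree.

*Proof.* **Step 1: relative classes.** Fix a gauge representative of each critical point. A possibly broken solution determines a spin$^c$ structure on $W_{vu}$, together with homotopy classes of identifications at its two ends. Call this the *class* of the solution. In defining it we forget the real structure and fill in the deleted ball. Classes compose under concatenation.

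The identities in (G1) and (G2), and the homotopies between continuation maps, are proved by counting ends of one-dimensional moduli spaces. The class is constant on each compactified component. The additional cancellations between trajectories on the extra $S^3$ end do not change the class either.

These identities therefore remain true when each solution is counted with its class as a formal coefficient, as in the usual construction of local coefficients [KM, §22.6]. The sums are finite by the same compactness theorems that define the original maps.

**Step 2: standard vertex data.** The metrics on the hypersurfaces of the cube need not be those of (G4). Apply formula (2) to the $(N+1)$-dimensional cube of complexes $\check C$, using continuation maps to and from the data of (G4). The result still counts broken solutions with their classes, and now every generator lies in the torsion spin$^c$ structure. Forgetting the classes gives (F4).

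**Step 3: weights.** The branch surface is a separating hypersurface in $[0,1]\times S^2$, so it is the regular zero set of a function $F:[0,1]\times S^3\to\mathbb C$. Thus $W=\{z^2=F\}$ has trivial normal bundle in $[0,1]\times S^3\times\mathbb C$, and is spin.

The group $H_1(W_{vu})$ is obtained from $H_1(Y_v)$ by identifying the generators of circles joined by an arc, where the based circle counts as zero. It is therefore free. So each $W_{vu}$ has a unique spin$^c$ structure $\mathfrak s_0$ with $c_1=0$, and it is restricted from $W$. Choose our critical point representatives in $\mathfrak s_0|_{Y_v}$. Classes then become elements of $H^2(W_{vu},\partial W_{vu})$, additive under concatenation.

Let $M$ be the branched double cover of $S^3$ minus small balls around the arcs of $C[v,u]$. Then $W_{vu}$ is $[0,1]\times M$ together with one 4-ball for each arc. Since $H^2(B^4,\partial B^4)=0$, the restriction
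$$H^2(W_{vu},\partial W_{vu})\to H^2([0,1]\times M,\{0,1\}\times M)=H^1(M)$$
is injective.

Fix a sheet of the cover over the open ball above $S^2$. For a segment $e$, join the based segment to $e$ by an arc in this ball. Its preimage is a loop $\gamma_e\subset M$, which we orient using the chosen sheet.

The orbifold fundamental group of the quotient of $M$ is generated by the order-two meridians $m_e$, based in the upper ball. These satisfy $m_{e_1}m_{e_2}m_{e_3}m_{e_4}=1$ around each arc. The group $\pi_1M$ consists of the even words, and $\gamma_e$ represents $m_em_p$. Hence the $\gamma_e$ generate $H_1(M)$ and satisfy the linear relations (1). Evaluation on them gives an injection
$$H^2(W_{vu},\partial W_{vu})\hookrightarrow G_{vu},$$
compatible with concatenation. We count each solution with this weight.

In $Y_v$, the class of $\gamma_e$ depends only on the circle containing $e$, and the unbased circles give a basis of $H_1(Y_v)$. So $H^1(Y_v)$ is identified with $G_v$. By the exact sequence of the pair, a solution has spin$^c$ structure $\mathfrak s_0$ exactly when its weight lies in $G_vG_u$.

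**Step 4: vertex homology.** Filter the weighted complex $\check C(Y_v)$ by the Morse index of $a$. Trajectories with $a$ fixed have trivial weight, so they still cancel. By (G4), the next differential is, for each $i$, the Morse differential of the universal cover of $T_v$. Hence the weighted homology has basis $(a_{\min},i)$, $i\ge0$.

Setting $t=1$ maps this homology isomorphically onto the corresponding tower in the unweighted homology. So the weighted cone map is surjective on homology, with one-dimensional kernel. Its cone $P_v$ has homology $\mathbb F$.

**Step 5: the remaining properties.** For the torsion structure $\mathfrak s_0$, the index is additive and independent of the homotopy class of the solution. It therefore defines a grading on $\bigoplus P_v$ in which every $\mathfrak s_0$-term of the differential has degree $-1$. In the same grading, every $\mathfrak s_0$-term of the map in (G2) has degree 0. By Step 3, this includes all terms of length at most one. Thus (a) holds, and (b) is (G3).

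The weighted continuation map at a vertex is a graded map between resolutions of $\mathbb F$, and it is a quasi-isomorphism at $t=1$. It is therefore not null-homotopic, and so it is a quasi-isomorphism. This proves (F2).

Property (F1) follows by restricting or transporting the auxiliary data. Pulling the data back by the deck transformation reverses every $\gamma_e$, which gives (F3). Finally, in the ordinary theory the parity of the index is independent of the spin$^c$ structure on the cobordism [KM, §22.4], which gives (F5). ∎

## 4. A twisted Szabó complex

Orient the arcs of $C$. Szabó's map on a face is the identity on passive circles. On active circles it is a sum of *terms*, each a pair of labelings of the starting and ending circles. The terms fall into five families A–E. We need only the following facts [Sz, §§2–6]; see also [SSS, §2].

**(S1)** The total map squares to zero for every configuration, and it is natural under orientation-preserving diffeomorphisms. Every term lowers δ by 1. No term changes the label of a segment from $x$ to $1$.

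**(S2)** Terms of type E have the following form.

- There is a *central starting circle*, labeled $1$, and a *central ending circle*, labeled $x$.
- Each arc is of one of two kinds. A *joining* arc connects the central starting circle to a circle labeled $x$ that has no other endpoint. A *splitting* arc cuts a single segment off the central starting circle, making an ending circle labeled $1$.
- A joining arc is *positive* if it points toward the central starting circle. A splitting arc is *positive* if its dual arc points away from the central ending circle. Otherwise the arc is negative.

Such a pair of labelings is a term exactly when all its arcs have the same sign. This includes Khovanov's terms $x\otimes1\mapsto x$ and $1\mapsto x\otimes1$.

**(S3)** In terms of the other types, no starting circle labeled $x$ contains exactly one arc endpoint.

**(S4)** On a ladybug the map is $\chi\cdot\mathrm{id}$ with $\chi\in\mathbb F$ (Szabó's types 8 and 16). Reversing one arc, or the orientation of $S^2$, changes $\chi$.

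Define $\sigma=\sigma_0+\sigma_1+\cdots$ on $\bigoplus K_v$ as follows. Take $\sigma_0$ as in §2. For $k\ge1$, take Szabó's $d_k$ and multiply each *positive* term of type E by
$$\prod_{e\text{ on both central circles}}t_e .$$
This weight is $t_c$ for the central starting circle $c$, divided by the weights of the circles cut off from it. It therefore lies in $G_vG_u$.

**Lemma 3.** $\sigma$ is a twisted cube, homogeneous of δ-degree $-1$, and $\sigma|_{t=1}=d^{Sz}$.

*Proof.* Only $\sigma^2=0$ needs proof. We prove it with the $t_e$ treated as independent polynomial variables.

Form a configuration $C^+$ by placing a small circle, a *leaf*, next to each segment $e$, with an arc pointing from the leaf to $e$. In Szabó's complex for $C^+$, the labelings in which every unmerged leaf is labeled $x$ span a subcomplex. Record a set $S$ of merged leaves by the monomial $\tau^S=\prod_{e\in S}\tau_e$. The subcomplex is then the Khovanov chain group of $C$ tensored with $\mathbb F[\tau_e]/(\tau_e^2)$. Its differential is linear over this ring, by naturality and because passive circles are unaffected.

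Consider a term that uses a face $C[v,u]$ and merges a nonempty set $S$ of leaves. By (S3) it has type E, and by our orientation of the leaf arcs it is positive. There are two cases.

- If $v=u$, all the leaves are attached to one circle $c$, whose label changes from $1$ to $x$. These terms sum to $\big(\prod_{e\in c}(1+\tau_e)+1\big)x_c$.
- If $v\ne u$, deleting the leaves gives a positive type E term of $C[v,u]$. By (S2), $S$ can be any set of segments lying on both of its central circles. Including $S=\emptyset$, that term acquires the coefficient $\prod(1+\tau_e)$, taken over those segments.

So the differential of the subcomplex is $\sigma$ with $t_e=1+\tau_e$. By (S1), $\sigma^2=0$ modulo the relations $t_e^2=1$.

A term of $\sigma$ contains $t_e$ at most once, and only if the label of $e$ changes from $1$ to $x$. This cannot happen in two consecutive terms. The entries of $\sigma^2$ thus have degree at most one in each $t_e$, and so they vanish. ∎

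**Lemma 4.** Every twisted cube is equivalent to one on $\bigoplus K_v$, graded by δ, with $f_0=\sigma_0$ and $f_1=\sigma_1$. If the original differential has only odd-degree terms, so does the new one.

*Proof.* Each $P_v$ is homotopy equivalent to a shift of $K_v$, so transfer gives $f_0=\sigma_0$. Each edge map is then a homogeneous cycle in $\mathcal H_{vu}$. At $t=1$ it is injective or surjective, by (b), so it is not a boundary.

The Koszul degrees in $K_v$ run from $-r_v/2$ to $r_v/2$, and $|r_v-r_u|=1$. Hence the edge map has Koszul degree $\pm\frac12$. Lemma 1(1) excludes $+\frac12$. It follows that the grading of the cube agrees with δ up to one overall shift.

By Lemma 1(3), $f_1$ and $\sigma_1$ represent the same nonzero class on each edge. So $f_1+\sigma_1=\partial\eta$ for some $\eta$ of length one and δ-degree 0. Conjugate by $1+\eta$. Both operations preserve oddness. ∎

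## 5. The ladybug invariant

On a ladybug, travel along either arc in either direction and turn right on reaching the circle. This selects two opposite segments. A *marking* is a choice of one of them.

Let $\alpha$ be the class in $G(C)/G_\emptyset$ of $t_c$, where $c$ is the circle containing the marked segment after surgery on the first arc. Define $\beta$ in the same way using the second arc. By (1), $\alpha$ and $\beta$ form a basis of $G(C)/G_\emptyset\cong\mathbb Z^2$. The other marking inverts both.

Given a twisted cube $f$ on the ladybug, localize at the kernel of $\mathbb F[G(C)]\to\mathbb F[\alpha^{\pm1},\beta^{\pm1}]$. The two middle vertex complexes become acyclic, because some $1+t_c$ becomes a unit. The first and last have homology $\mathbb F(\alpha,\beta)$, with a canonical generator coming from the nonzero class of $H(P_v)$. In the spectral sequence of the filtration by $|v|$, the differential $d_2$ is thus multiplication by an element
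$$\Psi_f\in\mathbb F(\alpha,\beta).$$
Equivalences preserve the canonical generators, so they preserve $\Psi_f$.

**Lemma 5.** There is a constant $\kappa\in\mathbb F$ such that, on every marked ladybug and for all orientations of its arcs,
$$\Psi_\sigma=\frac1{1+\alpha}+\frac1{1+\beta}+\kappa .$$
Forming $\sigma$ with the opposite orientation of $S^2$, while keeping the marking, changes $\kappa$. For every twisted cube $f$, the difference $\Psi_f-\Psi_\sigma$ is a Laurent polynomial.

*Proof.* Let $w$ be a middle vertex. The split sends $\xi_\emptyset$ to $\xi_w$. Let $b$ be an unbased active circle of $C_w$, and let $\zeta$ be the labeling with $1$ on $b$ only. Then $\xi_w=\sigma_0\zeta/(1+t_b)$.

The merge sends $\zeta$ to $\xi_{12}$ if $b$ is at the tail of the remaining arc, and to $t_b\xi_{12}$ if $b$ is at its head. Since $t_{\rm head}t_{\rm tail}\in G_\emptyset$, the contribution of $w$ to $d_2$ is $1/(1+t_{\rm tail})$ in both cases. Therefore
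$$\Psi_\sigma=\chi+\sum_w\frac1{1+t_{{\rm tail}(w)}} .$$
The two tail weights are $\alpha^{\pm1}$ and $\beta^{\pm1}$, and $1/(1+\alpha^{-1})=1+1/(1+\alpha)$. Reversing one arc changes both $\chi$ and one summand by 1, so it leaves $\Psi_\sigma$ unchanged. Reversing the orientation of $S^2$ changes only $\chi$. With naturality, this proves the first two claims.

For the last claim, normalize $f$ by Lemma 4. Then $f_2-\sigma_2$ is a chain map before localization. It acts on the homology $\mathbb F[\alpha^{\pm1},\beta^{\pm1}]$ as multiplication by $\Psi_f-\Psi_\sigma$. ∎

**Proposition 6.** In either Floer theory there is a constant $\kappa'\in\mathbb F$ such that every Floer cube on a marked ladybug has
$$\Psi_f=\frac1{1+\alpha}+\frac1{1+\beta}+\kappa'.$$

*Proof.* **Step 1: the function is universal.** By (F1) and (F2), it depends only on the oriented diffeomorphism type of the marked, based ladybug.

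Suppose a third arc splits a passive circle off a ladybug $C'$, producing a ladybug $C$. Take a Floer cube on the three-arc configuration and normalize it by Lemma 4. The components involving the third arc form a filtered chain map from the face $C'$ to the face $C$. At the first and last vertices, this map sends $\xi$ to $\xi$.

The variables $\alpha,\beta$ of the two faces agree modulo $G_{\{3\}}$. Localize at the prime ideal generated by the elements $1+t_c$, $t_c\in G_{\{3\}}$. The middle vertices of both faces become acyclic, and naturality of $d_2$ shows that $C'$ and $C$ have the same function $\Psi$.

Any passive circles can be joined one at a time to neighbouring circles. So we reduce to a ladybug with no passive circles, whose basepoint lies on one of four segments. Any two consecutive segments border a common region. A based passive circle in that region can be joined to either segment, so all four positions give the same function.

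Finally, if we ignore the basepoint, there is only one marked ladybug with ordered arcs and no passive circles, up to orientation-preserving diffeomorphism. So there is a single function $\Psi(\alpha,\beta)$. Comparing the two markings gives
$$\Psi(\alpha^{-1},\beta^{-1})=\Psi(\alpha,\beta).\tag{3}$$
By Lemma 5,
$$\Psi=\frac1{1+\alpha}+\frac1{1+\beta}+\varphi(\alpha,\beta)$$
for a Laurent polynomial $\varphi$, which also satisfies (3).

**Step 2: $\varphi$ is constant.** Take one circle with points $1,\dots,8$ in cyclic order. Let arcs $1,2,3,4$ have endpoints $(1,3)$, $(2,5)$, $(4,7)$, $(6,8)$ respectively. Draw arcs 1 and 3 inside the circle and arcs 2 and 4 outside. Let $t_i$ belong to the segment from point $i$ to point $i+1$, and put
$$\mu=t_1t_2,\qquad \nu=t_4t_5t_6,\qquad \mu'=t_2t_3t_4,\qquad \nu'=t_6t_7 .$$
These four weights are multiplicatively independent.

The resolutions consisting of one circle are $\emptyset$, $12$, $23$, $34$ and $1234$. Each resolution with $|v|$ odd has two circles, with mutually inverse weights. Tracing the circles gives:

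| $v$ | 1 | 3 | 2 | 4 | 123 | 134 | 124 | 234 |
|---|---|---|---|---|---|---|---|---|
| weight of one circle | $\mu$ | $\nu$ | $\mu'$ | $\nu'$ | $\mu\nu$ | $\mu$ | $\nu'$ | $\mu'\nu'$ |

Order the arcs $1,3,2,4$, take a Floer cube, and pass to the fraction field of $\mathbb F[G(C)]$. Only the five one-circle vertices survive to $E_1$, and $d_1=0$. The six faces of length two joining them are ladybugs. Using (3) to normalize the first variable, the equation $d_2^2=0$ reads
$$\Psi(\mu,\mu'^{\pm1})\Psi(\mu\nu,\nu'^{\pm1})+\Psi(\nu,\mu'^{\pm1})\Psi(\mu\nu,(\mu'\nu')^{\pm1})+\Psi(\nu,\nu'^{\pm1})\Psi(\mu,(\mu'\nu')^{\pm1})=0$$
for some signs, whose values do not matter.

Suppose the largest exponent $m$ of $\alpha$ in $\varphi$ is positive. Then $\Psi$ has degree $m$ as a rational function of $\alpha$. Substitute $\mu=\lambda^2$ and $\nu=\lambda$. The three products have degrees $5m$, $4m$ and $3m$ in $\lambda$, so their sum is not zero. This contradiction shows that $\varphi$ has no positive power of $\alpha$. By (3), it has no negative power either.

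Now order the arcs $2,4,1,3$. This exchanges the two slots in each factor, and the same argument shows that $\varphi$ does not involve $\beta$. ∎

From now on, form $\sigma$ with the orientation of $S^2$ for which $\kappa=\kappa'$. Then $\Psi_f=\Psi_\sigma$ on every ladybug face of every Floer cube.

## 6. Proof of Theorem A

Take a Floer cube for the configuration of $D$ and normalize it by Lemma 4. In this section "degree" means δ-degree.

**Step 1: the leading terms.** We arrange, by induction on $k$, that every term of $f_k-\sigma_k$ has degree at most $-2$. For $k\le1$ the difference is zero.

Let $k\ge2$ and assume the claim for smaller lengths. The equations $f^2=0$ and $\sigma^2=0$ give
$$\partial(f_k-\sigma_k)=\sum_{0<i<k}(f_if_{k-i}-\sigma_i\sigma_{k-i}).$$
Every term on the right has degree at most $-3$. Let $\psi$ be the part of $f_k-\sigma_k$ of degree at least $-1$. Since $\partial$ has degree $-1$, we get $\partial\psi=0$. On each face, the homogeneous components of $\psi$ are therefore cycles in $\mathcal H_{vu}$ of Koszul degree at least $k/2-1$.

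If $k\ge3$, these are all boundaries by Lemma 1(1). If $k=2$, the only possible exception is the component of Koszul degree 0 on a ladybug. That component induces $\Psi_f-\Psi_\sigma=0$ on homology, so it is a boundary by Lemma 1(2).

Thus $\psi=\partial\eta$ for some $\eta$ of length $k$, and conjugation by $1+\eta$ removes $\psi$. It leaves the terms of $f_k$ of degree at most $-2$ unchanged, so (a) is preserved. In the ordinary theory $\psi$ is odd by (F5). We then choose $\eta$ even, and the differential stays odd.

We obtain a cube $f=\sigma+\tilde\varepsilon$, equivalent to the Floer cube, in which $\tilde\varepsilon$ has length at least 2 and degree at most $-2$. In the ordinary theory its degree is at most $-3$.

**Step 2: the length-two error vanishes at $t=1$.** Fix a face $(v,u)$ of length two, and decompose
$$\tilde\varepsilon_{vu}=\sum_s\varepsilon^s$$
according to the coset $s\in G_{vu}/G_vG_u$ of the weight. By (a), the summand for the trivial coset is zero.

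Let $\bar f$ be $f$ with all weights inverted. Rescale the basis of each $K_v$ by elements of $G_v$ so that $\bar f_0=\sigma_0$. This is possible because $1+t_c^{-1}=t_c^{-1}(1+t_c)$, and it changes neither the cosets nor the values at $t=1$.

By (F2) and (F3), there is an equivalence $g$ from $f$ to $\bar f$. Its component $g_0$ is a graded quasi-isomorphism from $K_v$ to itself. By Lemma 1(2), $g_0$ is homotopic to the identity, so it equals the identity at $t=1$.

Take the part of $gf=\bar fg$ of length two and degree at most $-2$. The products $g_1f_1$ and $\bar f_1g_1$ have degree $-1$ and drop out. What remains is
$$g_0\tilde\varepsilon_{vu}+\bar\varepsilon_{vu}\,g_0=\partial g',$$
where $\bar\varepsilon$ is the part of $\bar f$ of degree at most $-2$, and $g'$ is a part of $g_2$.

The weights in $g_0$ and $\sigma_0$ lie in $G_v$ or $G_u$, so this equation holds separately for each coset. Setting $t=1$ gives
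$$\varepsilon^s|_{t=1}=\varepsilon^{s^{-1}}|_{t=1}.$$
The group $G_{vu}/G_vG_u$ is torsion-free, so its nontrivial elements fall into pairs $\{s,s^{-1}\}$. Hence $\tilde\varepsilon_{vu}|_{t=1}=0$.

Put $\varepsilon=\tilde\varepsilon|_{t=1}$. It has length at least 3 and the stated degrees, and $f|_{t=1}=d^{Sz}+\varepsilon$. Our equivalences, followed by the map in (F4), give the required filtered chain map. ∎

## 7. Proofs of the corollaries

*Proof of Corollary B.* Filter $(CKhr(D),d^{Sz}+\varepsilon)$ by δ. The part of the differential that lowers δ by exactly 1 is $d^{Sz}$. So this spectral sequence has second page $Sz(\bar L)$, its $r$-th differential lowers δ by $r$, and it converges to $\widetilde{HMR}(L,p)$. This proves (1) and (5).

Part (2) holds because $\varepsilon$ raises $h$ by at least 3.

For (3), let $d=\sum_{k\ge1}d_{(k)}$ be any differential on $CKhr(D)$, where $d_{(k)}$ raises $h$ by $k$. Consider $CKhr(D)\otimes\mathbb F[y]/(y^R)$ with the differential $\sum y^kd_{(k)}$. Its homology has dimension $\sum_{r=1}^R\dim E_r(d)$. To see this, split the filtered complex into single generators and cancelling pairs. A single generator contributes $R$ to both sides, and a pair with filtration difference $k$ contributes $2\min(k,R)$.

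Apply this to $d=d^{Sz}+\varepsilon$ and filter the resulting complex by δ, with $\delta(y)=0$. The second page is the homology of the same construction for $d^{Sz}$. This gives the inequality for sums starting at $r=1$, and the terms with $r=1$ are equal.

For (4), choose a bigraded deformation retraction of $(CKhr(D),d_1)$ onto $Khr(\bar L)$. Its homotopy lowers $h$ by 1 and raises δ by 1. Transfer both $d^{Sz}$ and $d^{Sz}+\varepsilon$ by formula (2), with $d_1$ in the role of $f_0$. The transfer maps are $h$-filtered and are isomorphisms on $E_2$.

Every term in the difference of the two transferred differentials contains a factor $\varepsilon$, so it lowers δ by at least 2. If $Khr(\bar L)$ has width at most 2, the difference is zero. ∎

*Proof of Corollaries C and D.* The same arguments apply to Bloom's complex, where $\varepsilon$ lowers δ by at least 3. The statements about Heegaard Floer homology follow from $\widetilde{HM}\cong\widehat{HF}$ [KLT]. Corollary D combines B(5) with Corollary C. ∎
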